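\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sli}{\mathfrak{sl}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Aut}{\operatorname{Aut}}
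\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{On closed Lorentzian manifolds with isometric causal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{53C50, 53C24, 57S20}
\keywords{Lorentzian manifolds, Killing fields, Brinkmann manifolds, rigidity results}

\begin{abstract}
    Let $M$ be a closed connected smooth Lorentzian manifold and let $V$ be a Killing field on $M$ that is nowhere spacelike. We prove that if the flow of $V$ is not relatively compact in the isometry group, then $M$ is foliated by Lorentzian $3$-manifolds modeled on $\SL(2,\R)$, on each of which $V$ is a horocyclic vector field. In that case $\nabla V$ has no zeros and $\pi_1(M)$ contains a non-abelian free group. It follows that the flow of a parallel lightlike vector field on a closed Lorentzian manifold is always relatively compact, as conjectured by Mehidi and Zeghib.
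\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Lorentzian manifold. The flow of a Killing field $V$ is called \emph{equicontinuous} if it is relatively compact in $\Iso(M,g)$. Its closure is then a torus, so it is also isometric for some Riemannian metric. This is automatic when $V$ is timelike at some point, but it can fail for lightlike fields. The basic example is the horocycle flow on a compact quotient $\Gamma\backslash\PSL(2,\R)$ with the metric given by the Killing form. Warped products with closed Riemannian manifolds give examples in all higher dimensions.

The Lie algebras of the groups $\Iso(M,g)$ were classified by Adams and Stuck \cite{AdamsStuck} and by Zeghib \cite{ZeghibDuke}, following Zimmer \cite{ZimmerAut}. That classification does not describe individual flows. In dimension $3$, Zeghib \cite{Zeghib3} classified the non-equicontinuous ones, and the lightlike ones among them are horocyclic.

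In higher dimensions the question has been open even for \emph{Brinkmann manifolds}, those for which $V$ is lightlike and parallel. Mehidi and Zeghib \cite{MZ} proved that closed Brinkmann manifolds are geodesically complete. They obtained partial results on the flow of $V$ and conjectured that it is always equicontinuous. Hanounah, Kath, Mehidi and Zeghib \cite{HKMZ} confirmed this for compact locally homogeneous plane waves. The general statement is recorded as a conjecture in the recent work \cite{AlloutChaib}.

This paper proves the conjecture. It also shows that, in every dimension, horocycle flows are the only source of non-equicontinuity for causal Killing fields. All manifolds and tensors are of class $C^\infty$, the universal cover of $M$ is $\widetilde{M}$, and the flow of $V$ is $\phi^t$.

We begin with the parallel case.

\begin{theorem}[Parallel fields]
    \label{thm:parallel}
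    The flow of a parallel lightlike vector field on a closed connected Lorentzian manifold is equicontinuous.
\end{theorem}

The next result treats all causal Killing fields.

\begin{theorem}[Causal Killing fields]
    \label{thm:causal}
    Let $V$ be a Killing field with $g(V,V) \leq 0$ on a closed connected Lorentzian manifold $M$, and suppose that its flow is not equicontinuous. Then $V$ is lightlike and has no zeros. Moreover, $\widetilde{M}$ carries a $\pi_1(M)$-invariant Lie algebra $\fs \simeq \sli(2,\R)$ of Killing fields with the following properties.
    \begin{enumerate}
        \item The elements of $\fs$ commute with $V$.
        \item At every point, their values span a $3$-dimensional Lorentzian subspace.
        \item At every point, $V$ is the value of a nilpotent element of $\fs$.
    \end{enumerate}
\end{theorem}

Thus the orbits of $\fs$ define a foliation of $M$. Each leaf is locally $\SL(2,\R)$ with a left invariant Lorentzian metric, and on it $V$ is a left invariant nilpotent field. This has dynamical and topological consequences.

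\begin{theorem}[Dynamics and fundamental group]
    \label{thm:dynamics}
    Under the hypotheses of Theorem~\ref{thm:causal}, the following hold.
    \begin{enumerate}
        \item The distribution $V^\perp$ is tangent to a transversely projective foliation.
        \item The tensor $\nabla V$ has no zeros.
        \item For almost every $x$, the norm of $D_x\phi^t$ is comparable to $t^2$ as $t \to \infty$.
        \item The image of $\pi_1(M) \rightarrow \Aut(\fs)$ contains a non-abelian free group.
    \end{enumerate}
\end{theorem}

So a causal Killing field is equicontinuous as soon as $\nabla V$ vanishes at one point, or $\pi_1(M)$ is amenable. As observed in \cite{AlloutChaib}, Theorem~\ref{thm:parallel} also settles the existence of closed geodesics in the Brinkmann case.

\begin{theorem}[Closed geodesics]
    \label{thm:geodesics}
    Every closed Brinkmann manifold admits a periodic Killing field without zeros, and it contains a closed geodesic.
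\end{theorem}

We comment on the hypotheses. Neither analyticity nor completeness is assumed. The causality condition cannot be dropped, even for parallel fields: the suspension of a hyperbolic automorphism of the $2$-torus is generated by a parallel spacelike field of a flat Lorentzian metric. We do not attempt to list, up to isometry, the manifolds in Theorem~\ref{thm:causal}.

Our method comes from the work of \'Olafsson and Quiroga-Barranco \cite{OQ} on isometric actions of $\widetilde{\mathrm{U}}(p,q)$, which builds on Gromov \cite{Gromov} and Zimmer \cite{ZimmerAut}. There, the action produces Killing fields that vanish at a generic point, and the centralizer of the action is identified through its structure as a module over them. Further invariant objects are added to the geometric structure so that these Killing fields preserve them too.

Here the acting group is $\R$ and the Killing fields so obtained have nilpotent linear part. They lead either to an ideal of Heisenberg type or to a copy of $\sli(2,\R)$. We exclude the first possibility by an argument on discrete subgroups. In the second, we add the asymptotic shear of the flow to the geometric structure, and this lets us extend $\sli(2,\R)$ to all of $M$. Two other ingredients are not new. The integrability of $V^\perp$ is a case of Zeghib's theorem on approximately stable foliations \cite{ZeghibGAFA}. Compact locally homogeneous submanifolds obtained from Gromov's theory are used by Frances \cite{Frances} and in \cite{MZ}. We include proofs of both in the form needed.

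Section~\ref{sec:Killing} introduces the shear of a lightlike flow. Section~\ref{sec:centralizer} studies the centralizer and excludes the Heisenberg case. Section~\ref{sec:horocyclic} constructs $\fs$, and Section~\ref{sec:proofs} deduces the theorems above. The Appendix contains the results on Lie groups that we use.

\section{Killing fields of lightlike flows}
\label{sec:Killing}
Our sign convention for the curvature $R$ is such that a Killing field $X$ satisfies $\nabla_v(\nabla X) = R(v,X)$. We write $A = \nabla V$ and $\omega = g(V,\cdot)$. If $g(V,V) \equiv 0$, then differentiating once and twice gives
\begin{equation}
    \label{eq:null}
    AV = 0, \qquad g(Av,Av) + g(R(v,V)v,V) = 0.
\end{equation}

\begin{lemma}
    \label{lem:proper}
    Let $V$ be a Killing field on $M$ whose flow is not equicontinuous. Then the orbit of every frame leaves all compact sets as $t \to \infty$. If $g(V,V) \leq 0$, then $V$ is lightlike and has no zeros.
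\end{lemma}
\begin{proof}
    Every orbit map of the Lie group $\Iso(M,g)$ in the frame bundle is a closed embedding \cite[Theorem~I.3.2]{Kobayashi}. A one-parameter subgroup of a Lie group is either relatively compact or proper. This proves the first claim.

    A negative level set of $g(V,V)$ is compact and invariant, and along it the flow preserves the positive definite form $g - 2\omega^2/g(V,V)$. By the first claim there is no such level set. At a zero of $V$, \eqref{eq:null} shows that the image of $A$ is isotropic. The skew map $A$ then has rank at most $1$, so it vanishes. This would force $V \equiv 0$.
\end{proof}

Until the end of Section~\ref{sec:horocyclic} we assume that $V$ is a lightlike Killing field without zeros and that its flow is not equicontinuous.

The bundle $\mS = V^\perp/\R V$ has a Euclidean metric $\langle\cdot,\cdot\rangle$, which is invariant under the flow and identifies $\mS$ with its dual. Let $m$ be its rank. Fix a lightlike vector field $U$ with $\omega(U) = 1$ and put $\theta = g(U,\cdot)$. When needed, we identify $\mS$ with $\{U,V\}^\perp$. For $e \in \mS_x$ consider the skew endomorphism
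\[
    N_e = e \otimes \omega - V \otimes g(e,\cdot).
\]
Thus $N_e U = e$, and $N_e v = -\langle e,v\rangle V$ for $v \in V^\perp$.

Let $F$ be the bundle of frames that have the same Gram matrix as the frames $(V,e_1,\dots,e_m,U)$ with $e_1, \dots, e_m$ orthonormal in $\mS$. Let $P \subset F$ consist of the frames with first vector $V$. Let $P_U \subset P$ be the compact set of those with last vector $U$. The maps $\exp(N_e)$ define a right action on $P$ of a unipotent group isomorphic to $\R^m$, and $P = P_U \cdot \R^m$.

The \emph{shear} $b_t$ and its generator $\zeta$ are the sections of $\mS$ given by
\[
    b_t = \big((\phi^t)^*\theta - \theta\big)\big|_{V^\perp} = \int_0^t (\phi^s)^*\zeta \, ds,
    \qquad \zeta = (\mathcal{L}_V \theta)\big|_{V^\perp}.
\]
We have $|b_t| \leq C_0|t|$ for a constant $C_0$, and $(\phi^t)^*U = \exp(N_{b_t})U$. Hence $\|D_x\phi^t\|$ is comparable to $1 + |b_t(x)|^2$. By Lemma~\ref{lem:proper}, $|b_t(x)| \to \infty$ as $t \to \infty$, for every $x$.

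The next result produces infinitesimal isotropy from the flow.

\begin{lemma}
    \label{lem:isotropy}
    Let $T$ be an invariant tensor field on an invariant open set $O$, and let $y \in O$. Suppose that $t_k \to \infty$, that the points $\phi^{t_k}(y)$ lie in a compact subset of $O$, and that $b_{t_k}(y)/|b_{t_k}(y)| \to e$. Then $N_e \cdot T_y = 0$.
\end{lemma}
\begin{proof}
    If $p \in P_U$ is a frame at $y$, then $\phi^t$ maps the frame $\exp(N_{b_t})p$ into $P_U$. So the tensors $\exp(-N_{b_{t_k}}) \cdot T_y$ are bounded. By (F1) in the Appendix, $b_{t_k}(y)$ stays at bounded distance from the subspace $\{e' : N_{e'} \cdot T_y = 0\}$. Since $|b_{t_k}(y)| \to \infty$, this subspace contains $e$.
\end{proof}

\begin{lemma}
    \label{lem:foliation}
    There is an invariant smooth section $\beta$ of $\mS$ with $A = -N_\beta$. The distribution $V^\perp$ is tangent to a totally geodesic foliation $\FF$. Along its leaves $\nabla$ induces a connection on $\mS$, for which $\nabla_V = \mathcal{L}_V$.
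\end{lemma}
\begin{proof}
    By Lemma~\ref{lem:isotropy}, at each point there is $e \neq 0$ with $N_e \cdot R = 0$. Let $v \in V^\perp$ be orthogonal to $e$. Evaluating $N_e \cdot R$ on $(v,V,v,e)$ gives $g(R(v,V)v,V) = 0$. By \eqref{eq:null}, $Av$ is an isotropic vector of $V^\perp$, so $Av \in \R V$. Hence the skew map that $A$ induces on $\mS$ vanishes on a hyperplane, and so it is zero.

    Define $\beta$ by $Av = \langle\beta,v\rangle V$ for $v \in V^\perp$. Then $A + N_\beta$ is skew and vanishes on a hyperplane, so $A = -N_\beta$. For sections $v, v'$ of $V^\perp$ we get $g(\nabla_v v',V) = -g(v',Av) = 0$. The remaining claims follow.
\end{proof}

We write $\beta(v)$ for $\langle\beta,v\rangle$, and similarly for other sections of $\mS$. Lemma~\ref{lem:foliation} gives $AU = -\beta$ and, for $v \in V^\perp$,
\begin{equation}
    \label{eq:nablatheta}
    (\nabla_v\theta)(V) = -\beta(v), \qquad (\nabla_V\theta)(v) = \zeta(v) - \beta(v).
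\end{equation}

The $1$-jets $(X,\nabla X)$ of local Killing fields are the parallel sections of the bundle $TM \oplus \so(TM)$ for the connection
\[
    D_v(w,\Phi) = \big(\nabla_v w - \Phi v,\ \nabla_v\Phi - R(v,w)\big).
\]
Let $\VV \simeq \R \oplus \mS$ be the subbundle formed by the elements
\[
    [\tau,e] = (\tau V,\ \tau A + N_e).
\]
In particular, $[1,0]$ is the $1$-jet of $V$.

\begin{lemma}
    \label{lem:transport}
    The bundle $\VV$ is parallel along the leaves of $\FF$. For $v \in V^\perp$,
    \begin{equation}
        \label{eq:transport}
        D_v[\tau,e] = \big[\, d\tau(v) + e(v),\ \nabla_v e + \beta(v)e + e(v)\beta \,\big].
    \end{equation}
    For a smooth section $e$ of $\mS$ we have $D_U[0,e] = (-e,\nabla_U N_e)$, and the first component $w$ of $D_U D_U[0,e]$ satisfies $\omega(w) = -2\beta(e)$.
\end{lemma}
\begin{proof}
    Formula \eqref{eq:transport} follows from $A = -N_\beta$, from $\nabla_v A = R(v,V)$, and from $\nabla_v N_e = N_{\nabla_v e} + \beta(v)N_e$. The formula for $D_U[0,e]$ is immediate, and it gives $w = -\nabla_U e - (\nabla_U N_e)U$. Differentiating $g(e,V) = 0$ and $N_e V = 0$ we obtain
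    \[
        \omega(\nabla_U e) = -g(e,AU) = \beta(e), \qquad
        \omega\big((\nabla_U N_e)U\big) = g(U,N_e AU) = \beta(e). \qedhere
    \]
\end{proof}

The \emph{drift} at $x$ is $\overline{b}(x) = \lim_{t\to\infty} b_t(x)/t$, when the limit exists. It is transported by the same connection.

\begin{lemma}
    \label{lem:drift}
    If the drift exists at a point, then it exists on the whole leaf of $\FF$ through that point. On this leaf the line spanned by $[1,\overline{b}]$ is $D$-parallel. Equivalently, $\xi = \overline{b}$ satisfies
    \begin{equation}
        \label{eq:Riccati}
        \nabla_v\xi = \xi(v)(\xi - \beta) - \beta(v)\xi, \qquad v \in V^\perp.
    \end{equation}
\end{lemma}
\begin{proof}
    For $v \in \{U,V\}^\perp$ we have $D\phi^t(v) = v_1 + b_t(v)V$, with $v_1 \in \{U,V\}^\perp$ and $|v_1| = |v|$. We also have $\nabla\big((\phi^t)^*\theta\big) = (\phi^t)^*\nabla\theta$ and $(\phi^t)^*\zeta = \partial_t b_t$. Together with \eqref{eq:nablatheta}, this gives
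    \[
        \nabla_v b_t = b_t(v)(\partial_t b_t - \beta) - \beta(v)b_t + O(1)
    \]
    for bounded $v$, uniformly in $t$. The same holds for $v = V$, because $\nabla_V b_t = (\phi^t)^*\zeta - \zeta$.

    Let $c : [0,1] \rightarrow M$ be a smooth path in a leaf. Solve $\dot{t} = -b_t(\dot{c})$ along $c$. Since $|b_t| \leq C_0|t|$, the map $t(0) \mapsto t(1)$ is an increasing homeomorphism of $\R$. The section $B(s) = b_{t(s)}(c(s))$ satisfies
    \[
        \nabla_{\dot{c}} B = -B(\dot{c})\beta - \beta(\dot{c})B + O(1).
    \]
    By \eqref{eq:transport}, this says that $D_{\dot{c}}[t,B] = O(1)$. So, if $\Pi_c$ is the parallel transport of $\VV$, then
    \[
        [t(1),B(1)] = \Pi_c[t(0),B(0)] + O(1).
    \]
    Suppose that the drift exists at $c(0)$. Then $[t(1),B(1)]/t(0)$ converges, as $t(0) \to \infty$, to the non-zero vector $[\tau,e] = \Pi_c[1,\overline{b}(c(0))]$. As $|e| \leq C_0\tau$, we have $\tau > 0$. Hence the drift at $c(1)$ exists and equals $e/\tau$.
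\end{proof}

\section{The centralizer of lightlike flows}
\label{sec:centralizer}
Let $O$ be an open subset of $M$, and let $\sigma$ be a finite family of tensor fields on $O$ that contains $V$ and $R$. The components of the tensors $\nabla^j T$, for $T \in \sigma$ and $j \leq r$, define an equivariant map $\kappa_r$ from $F|_O$ to a vector space. Choose $r \geq 1$ so that $d\kappa_r$ attains the largest rank that occurs over all points and all orders. This rank is attained precisely over a non-empty open set $O_0 \subset O$. We recall the following classical result (see \cite{Nomizu,Gromov}).

\begin{proposition}
    \label{prop:Nomizu}
    Over $O_0$, the vectors in $\ker d\kappa_r$ are exactly the values of the lifts to $F$ of the local Killing fields that preserve $\sigma$. These fields form a locally constant sheaf on $O_0$.
\end{proposition}
\begin{proof}
    The standard horizontal and vertical fields $E_i$ form a parallelism of $F$. Its structure functions $c_{ij}^k$ are constants or components of $R$, and each $E_i\kappa_r$ is a linear function of $\kappa_{r+1}$. Over $O_0$, the spaces $\ker d\kappa_r = \ker d\kappa_{r+1}$ form a subbundle of $TF$.

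    Consider the connection whose derivative along $E_i$ is $Z \mapsto [E_i,Z]$. It preserves this subbundle, since $[E_i,Z]\kappa_r = -Z(E_i\kappa_r) = 0$. Its curvature there is $-\sum_k Z(c_{ij}^k)E_k = 0$. The parallel sections are the local fields that commute with the parallelism and annihilate $\kappa_r$. These are the lifts in the statement.
\end{proof}

Let $W \subset O_0$ be a small foliated chart with transverse coordinate $u$, and let $\fk$ be the Lie algebra of Killing fields on $W$ that preserve $\sigma$. Its elements commute with $V$. So each $X \in \fk$ preserves $\FF$ and induces a vector field $\overline{X}$ on the interval of plaques. Let $\fk_0$ be the kernel of $X \mapsto \overline{X}$, and let $\overline{\fk}$ be its image.

For $y \in W$, let $\fu_y \subset \fk$ consist of the fields whose $1$-jet at $y$ has the form $[0,e]$, and let $\EE_y \subset \mS_y$ be the corresponding space of vectors $e$. By Proposition~\ref{prop:Nomizu}, $e \in \EE_y$ if and only if $N_e$ annihilates all the tensors $(\nabla^j T)_y$ with $T \in \sigma$. The algebra $\fu_y$ is Abelian, since the bracket of two of its elements has zero $1$-jet at $y$.

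\begin{lemma}
    \label{lem:module}
    Let $e$ be a smooth section of $\mS$ with values in $\EE$, and let $X_y \in \fu_y$ be the field with $1$-jet $[0,e(y)]$ at $y$. Let $c$ be the integral curve of $U$ through a point $y$, and put $X_s = X_{c(s)}$.
    \begin{enumerate}
        \item The field $Y = -\partial_s X_s|_{s=0} \in \fk$ satisfies $Y_y = e$ and $[X_y,Y]_y = |e|^2V$.
        \item The field $\overline{X}_y$ has zero $1$-jet at $u(y)$. Its second derivative there is non-zero if and only if $\beta(e) \neq 0$ at $y$. In that case $\overline{\fk}$ is transitive at $u(y)$.
        \item Every $\fk$-invariant section $Z$ of $\mS$ satisfies $\nabla_e Z = \beta(Z)e - \langle e,Z\rangle\beta$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    The $1$-jets at $y$ of $\partial_s X_s$ and $\partial_s^2 X_s$, for $s = 0$, are $D_U[0,e]$ and $D_U D_U[0,e]$. By Lemma~\ref{lem:transport}, $Y_y = e$ and $(\nabla Y)_y = -\nabla_U N_e$. Then $[X_y,Y]_y = -N_e e = |e|^2V$, which gives (1).

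    The flow of $X_y$ fixes $y$ and acts trivially on $T_yM/V^\perp$, so $\overline{X}_y$ has zero $1$-jet. Write $\overline{X}_s = f(s,u)\partial_u$. Both $f$ and $f_u$ vanish along the curve $u = u(c(s))$, and differentiating gives $f_{ss} = f_{uu}\dot{u}^2$ on it. By Lemma~\ref{lem:transport}, $f_{ss}$ is a non-zero multiple of $\beta(e)$. This proves (2).

    For $v \in V^\perp$ we have, at $y$ and modulo $V$,
    \[
        \nabla_v Y = -(\nabla_U N_e)v \equiv \beta(v)e - \langle e,v\rangle\beta.
    \]
    Invariance of $Z$ under $Y$ means that $\nabla_e Z \equiv \nabla_Z Y$. This proves (3).
\end{proof}

For the rest of this section we take $O = M$ and $\sigma = \{V,R\}$, so that $\fk$ is the local centralizer of the flow. We write $M_0$ for $O_0$. The orbits of this centralizer turn out to be compact.

\begin{proposition}
    \label{prop:compact}
    Let $p \in P$ be a frame at $x \in M_0$. Let $Q$ be the connected component of $p$ in the level set of $\kappa_{r+1}$, and let $J \subset \R^m$ be the stabilizer of $\kappa_{r+1}(p)$.
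    \begin{enumerate}
        \item The set $Q$ is a closed submanifold of $P|_{M_0}$, and $Q = C \cdot J$ for a compact set $C$.
        \item There is a Lie algebra $\fh$ of vector fields on $Q$, evaluating isomorphically onto every tangent space, and an anti-isomorphism $\fk \rightarrow \fh$. The latter maps $V$ to its lift to $Q$, and it maps $\fu_x$ to the Lie algebra of the $J$-action.
        \item The projection $\Sigma$ of $Q$ is a compact submanifold of $M_0$, whose tangent spaces consist of the values of the local centralizer. Any two of its points are related by a local isometry of $M$ that preserves $V$.
    \end{enumerate}
\end{proposition}
\begin{proof}
    Let $Q'$ be the whole level set. It lies in $P$, because the components of $V$ are constant on it. The matrix $(E_i\kappa_r)$ is also constant on $Q'$. So $Q'$ lies over $M_0$, and it is a closed submanifold whose tangent spaces are spanned by a fixed space $\fh$ of constant linear combinations of the $E_i$. The structure functions are constant on $Q'$, so $\fh$ is a Lie algebra.

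    Write an element of $Q'$ as $q\exp(N_b)$ with $q \in P_U$. Then $\exp(N_b) \cdot \kappa_{r+1}(p) = \kappa_{r+1}(q)$ is bounded. By (F1), $J$ is a linear subspace and $b$ is at bounded distance from it. So $Q'$ is cocompact under $J$, and so is its closed $J$-invariant subset $Q$. This proves (1).

    Near $p$, the lifts of the elements of $\fk$ commute with $\fh$ and span $TQ$. As for right and left invariant fields on a Lie group, evaluation at $p$ gives an anti-isomorphism $\fk \rightarrow \fh$. The lift of $V$ belongs to $\fh$, since the components of $V$ and $A$ are constant on $Q$. The fields in $\fu_x$ correspond to the vertical fields of $J$. This proves (2).

    The full stabilizer $I$ of $\kappa_{r+1}(p)$ acts freely and properly on $Q'$, and the compact manifold $Q'/I$ is injectively immersed in $M$. The set $\Sigma$ is one of its components, and (3) follows from Proposition~\ref{prop:Nomizu}.
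\end{proof}

The dimension of $\EE_y$ is upper semicontinuous. So we can choose the chart $W \subset M_0$ so that $\EE$ is a smooth subbundle over $W$. The following result is the core of Theorem~\ref{thm:parallel}.

\begin{proposition}
    \label{prop:Heisenberg}
    There is a point $x \in W$ at which $\beta$ is not orthogonal to $\EE_x$.
\end{proposition}
\begin{proof}
    Suppose otherwise. After shrinking $W$, the algebra $\overline{\fk}$ either is zero or contains a nowhere vanishing field. By Lemma~\ref{lem:module}(2) and Lie's theorem (F2), we have $\fu_y \subset \fk_0$ for every $y \in W$.

    Let $\fa_y = \fu_y \oplus \R V$. It consists of the elements of $\fk$ whose $1$-jet at $y$ lies in $\VV$. By Lemma~\ref{lem:transport}, $\fa_y$ depends only on the plaque of $y$. The local flows of $\fk$ permute these algebras, and those of $\fk_0$ preserve each of them. So $\fa_y$ is an Abelian ideal of $\fk_0$, and
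    \[
        [\fa_y,\fa_{y'}] \subset \fa_y \cap \fa_{y'}.
    \]

    Fix $x \in W$ and let $c$ be the integral curve of $U$ through $x$. Let $X \in \fu_{c(s)}$ have $1$-jet $[0,e]$ with $|e| = 1$. Then $X$ vanishes at $c(s)$ and $\nabla_U X = e$ there. So the component of $X(c(s'))$ in $\{U,V\}^\perp$ has norm $|s'-s| + O(|s'-s|^2)$, uniformly in $X$. On the other hand, the elements of $\fa_{c(s')}$ are parallel to $V$ at $c(s')$. Hence $\fa_{c(s)} \cap \fa_{c(s')} = \R V$ for small $s \neq s'$.

    The space $\fn = \sum_{|s| < \varepsilon}\fa_{c(s)}$ does not depend on $\varepsilon$ once $\varepsilon$ is small. So the local flows of $\fk$ preserve it, and it is an ideal of $\fk$. We have just shown that $[\fn,\fn] \subset \R V$. The field $Y$ of Lemma~\ref{lem:module}(1), taken at $x$, lies in $\fn$. Hence no non-zero element of $\fu_x$ is central in $\fn$.

    We transfer $V$, $\fn$ and $\fj = \fu_x$ to the manifold $Q$ of Proposition~\ref{prop:compact}. The hypotheses of Proposition~\ref{prop:discrete} then hold. So the orbit of some frame is bounded along a sequence $t_k \to \infty$, which contradicts Lemma~\ref{lem:proper}.
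\end{proof}

\section{The centralizer of horocyclic flows}
\label{sec:horocyclic}
Fix $x$ as in Proposition~\ref{prop:Heisenberg}, and let $\Sigma$ be the compact submanifold through $x$ given by Proposition~\ref{prop:compact}. By Lemma~\ref{lem:module}(2), $\Sigma$ is transverse to $\FF$. Since it is tangent to $V$, it is Lorentzian. The choice of $U$ has been arbitrary so far, and we now take $U$ tangent to $\Sigma$ along $\Sigma$.

By Proposition~\ref{prop:compact}(3), $\EE$ is a smooth subbundle near $\Sigma$, say of rank $k$. By Lemma~\ref{lem:module}(1), it is tangent to $\Sigma$. Let $\nu$ be the orthogonal projection of $\beta$ to $\EE$. This section is invariant under the local centralizer, so $a = |\nu|^2 = \beta(\nu)$ is a positive constant on $\Sigma$.

\begin{lemma}
    \label{lem:driftSigma}
    The drift exists and equals $2\nu$ at almost every point of $\Sigma$.
\end{lemma}
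\begin{proof}
    The flow preserves a finite smooth measure on the compact bundle of orthonormal frames of $\mS|_\Sigma$. By Birkhoff's theorem, $\overline{b}$ exists almost everywhere on $\Sigma$. By Lemma~\ref{lem:isotropy}, it takes values in $\EE$. Put $z = \langle\overline{b},\nu\rangle$. Since $\nu$ is invariant, $\int_\Sigma z = \int_\Sigma\zeta(\nu)$.

    We compute this integral by the divergence theorem. Regard $\nu$ as a vector field in $\{U,V\}^\perp$, and let $(e_i)$ be an orthonormal basis of $T\Sigma \cap \{U,V\}^\perp$. By \eqref{eq:nablatheta} and $AU = -\beta$,
    \begin{align*}
        \dv_\Sigma\nu &= \sum_i \langle\nabla_{e_i}\nu,e_i\rangle + g(\nabla_V\nu,U) + g(\nabla_U\nu,V) \\
            &= \sum_i \langle\nabla_{e_i}\nu,e_i\rangle + 2a - \zeta(\nu).
    \end{align*}
    Choose each $e_i$ either in $\EE$ or orthogonal to it. By Lemma~\ref{lem:module}(3), those in $\EE$ contribute $(k-1)a$ to the sum. Along a plaque, $\EE$ is spanned by the components $e$ of the $1$-jets $[\tau,e]$ of Killing fields. So \eqref{eq:transport} shows that $\nabla_v$ preserves $\EE$ when $v$ is orthogonal to $\EE$, and the other $e_i$ contribute nothing. Therefore
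    \begin{equation}
        \label{eq:average}
        \int_\Sigma z = (k+1)\,a\operatorname{vol}(\Sigma).
    \end{equation}

    Now follow an integral curve of $\nu$ in $\Sigma$ on which $\overline{b}$ exists. By Lemma~\ref{lem:module}(3), $\nabla_\nu\nu = a(\nu - \beta)$, which is orthogonal to $\EE$. Then \eqref{eq:Riccati} gives
    \[
        \dot{z} = z^2 - 2az.
    \]
    The curve is complete and $z$ is bounded, so $z \leq 2a$. Comparing with \eqref{eq:average}, we get $k = 1$ and $z = 2a$ almost everywhere. That is, $\overline{b} = 2\nu$.
\end{proof}

From now on $O$ denotes the union of the leaves of $\FF$ that meet $\Sigma$. It is an invariant open set.

\begin{lemma}
    \label{lem:xi}
    On $O$, the drift agrees almost everywhere with a smooth invariant section $\xi$ of $\mS$ that has no zeros and satisfies \eqref{eq:Riccati}.
\end{lemma}
\begin{proof}
    Let $y_0 \in O$. For $y$ near $y_0$, choose a smooth family of leafwise paths $c_y$ ending at $y$, whose initial points lie on a fixed arc of $\Sigma$ transverse to $\FF$. Put $[\tau(y),e(y)] = \Pi_{c_y}[1,2\nu]$. This depends smoothly on $y$. By \eqref{eq:transport}, $e$ solves a homogeneous linear equation along $c_y$, so $e(y) \neq 0$.

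    By Lemmas~\ref{lem:drift} and \ref{lem:driftSigma} and Fubini's theorem, $\overline{b} = 2\nu$ at almost every point of the arc. So, for almost every $y$, we have $\tau(y) > 0$ and $\overline{b}(y) = e(y)/\tau(y)$. Then $|e| \leq C_0\tau$ everywhere by continuity, and so $\tau > 0$ everywhere.

    The locally defined smooth sections $\xi = e/\tau$ agree on overlaps. They satisfy \eqref{eq:Riccati} on almost every plaque, and hence everywhere. The case $v = V$ of that equation is the invariance of $\xi$.
\end{proof}

We now add the drift to the geometric structure.

\begin{proposition}
    \label{prop:sl2}
    On $O$ we have $2\beta(\xi) = |\xi|^2$. Moreover, $O$ carries a locally constant sheaf $\fs$ of Lie algebras of Killing fields, isomorphic to $\sli(2,\R)$, that satisfies (1), (2) and (3) of Theorem~\ref{thm:causal}.
\end{proposition}
\begin{proof}
    Take $\sigma = \{V,R,N_\xi\}$ on $O$. By Poincar\'e recurrence and Lemma~\ref{lem:isotropy}, $N_\xi$ annihilates the tensors $\nabla^j T$, for $T \in \sigma$, at almost every point. So it does at every point of $O$.

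    Applying Proposition~\ref{prop:Nomizu} to all open subsets of $O$, we obtain a dense open set covered by charts $W$ as in Section~\ref{sec:centralizer}. On such a chart, $\fk$ preserves $\xi$, and for each $y \in W$ it contains a field $X_y$ with $1$-jet $[0,\xi(y)]$. Lemma~\ref{lem:module}(3) and \eqref{eq:Riccati} give two expressions for $\nabla_\xi\xi$:
    \[
        \beta(\xi)\xi - |\xi|^2\beta = |\xi|^2(\xi - \beta) - \beta(\xi)\xi.
    \]
    Thus $2\beta(\xi) = |\xi|^2 \neq 0$ on $W$, and by density on all of $O$. By Lemma~\ref{lem:module}(2) and (F2), $\overline{\fk}$ is $\sli(2,\R)$ acting projectively, and $\overline{X}_y$ is a non-zero nilpotent element.

    The field $V + X_y$ has $1$-jet $[1,\xi(y)]$. By \eqref{eq:Riccati}, the line $\ell_u = \R(V + X_y)$ depends only on the plaque $u = u(y)$. The local flows of $\fk$ permute these lines transitively, so their span $\fs$ is an ideal of $\fk$. We also have $[\fk_0,\ell_u] \subset \ell_u \cap \fk_0 = 0$. So $\fs$ is a module over $\overline{\fk} \simeq \sli(2,\R)$. It is generated by the line $\ell_u$, which is invariant under the Borel subalgebra that fixes $u$. Hence $\fs$ is irreducible, and the non-zero homomorphism $\fs \rightarrow \overline{\fk}$ is an isomorphism. The element $V + X_y$ is nilpotent in $\fs$, and its value at $y$ is $V$.

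    To pass to all of $O$, let $\II$ be spanned by the sections
    \[
        [1,\xi], \qquad D_U[1,\xi] = D_U[0,\xi], \qquad D_U D_U[0,\xi].
    \]
    By Lemma~\ref{lem:transport}, their first components are $V$, $-\xi$, and a vector $w$ with $\omega(w) = -|\xi|^2 \neq 0$. These three vectors are independent and span a Lorentzian subspace. So $\II$ is a smooth subbundle of rank $3$ over $O$.

    Over each chart $W$ as above, $\II$ is the bundle of $1$-jets of $\fs$. By density, $D$ preserves $\II$ and is flat on it everywhere. Its parallel sections form a locally constant sheaf of Killing fields on $O$ that extends $\fs$. The bracket relations, the commutation with $V$, and the nilpotency of the element with $1$-jet $[1,\xi(y)]$ all extend by continuity.
\end{proof}

\begin{proposition}
    \label{prop:O=M}
    We have $O = M$.
\end{proposition}
\begin{proof}
    Let $O_\varrho$ be the set of endpoints of the Lipschitz paths that start on $\Sigma$, stay in one leaf, and have length at most $\varrho$ when measured in $\mS$. Then $O = \bigcup_\varrho O_\varrho$.

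    Each $O_\varrho$ is compact. Indeed, given such a path $c$ on $[0,1]$, solve $\dot{t} = -\theta(\dot{c}) - b_t(\dot{c})$ with $t(1) = 0$. The path $\phi^{t(s)}(c(s))$ starts on $\Sigma$, has the same endpoint and the same length in $\mS$, and is orthogonal to $U$. Such paths have bounded length for a fixed Riemannian metric, so the Arzel\`a--Ascoli theorem applies.

    Each $O_\varrho$ is also invariant under the local flows of $\fs$. Indeed, a local section of $\fs$ at the endpoint of $c$ can be continued along $c$. It is tangent to $\Sigma$ at $c(0)$ by Proposition~\ref{prop:compact}(3). For small times, its flow carries $c$ to a leafwise path of the same length that starts on $\Sigma$. So $O_\varrho$ meets each integral curve in a subset that is both open and closed.

    Suppose that $O \neq M$. Since $O$ is open and is a union of leaves, there is a foliated chart $\Delta \times (-1,1)$, with $\Delta$ a ball, such that $\Delta \times (-1,0) \subset O$ and $\Delta \times \{0\}$ is disjoint from $O$. Take a basis of $\fs$ on $\Delta \times (-1,0)$. Parallel transport for $D$ along the vertical lines extends it to smooth vector fields on $\Delta \times (-1,0]$.

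    Let $f_1(u)$, $f_2(u)$, $f_3(u)$ be their transverse components. The Wronskian of three vector fields on an interval does not depend on the coordinate. By (F2), the Wronskian of the $f_i$ is therefore a non-zero constant on $(-1,0)$. Hence $f_i(0) \neq 0$ for some $i$. So an integral curve of a section of $\fs$ starts in $O$ and converges to a point of $\Delta \times \{0\}$. This is impossible, since the curve stays in a compact set $O_\varrho \subset O$.
\end{proof}

\section{Proof of the Main Results}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:parallel}}
If $V$ is parallel, then $\beta = 0$. A non-equicontinuous flow would contradict Proposition~\ref{prop:Heisenberg}.

\subsection{Proof of Theorems~\ref{thm:causal} and \ref{thm:dynamics}}
By Lemma~\ref{lem:proper}, $V$ is lightlike and has no zeros. By Propositions~\ref{prop:sl2} and \ref{prop:O=M}, the sheaf $\fs$ is defined on all of $M$. Its global sections on $\widetilde{M}$ form the Lie algebra required in Theorem~\ref{thm:causal}.

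The distribution $V^\perp$ is integrable by Lemma~\ref{lem:foliation}. The algebra $\fs$ acts transitively and faithfully on the local leaf spaces, so (F2) gives a transverse projective structure. This is part (1) of Theorem~\ref{thm:dynamics}. Part (2) follows from $A = -N_\beta$ and $2\beta(\xi) = |\xi|^2 \neq 0$. Part (3) holds because $b_t/t \to \xi \neq 0$ almost everywhere.

Suppose that (4) fails. By the Tits alternative \cite{Tits}, the image of $\pi_1(M)$ is virtually solvable. So, after passing to a finite cover of $M$, we may assume that it preserves a line in $\fs$. The values of this line define an invariant line field on $M$, which is transverse to $\FF$ on a non-empty invariant open set. On that set it is spanned by an invariant vector field $Z$ with $\omega(Z) = 1$. By Poincar\'e recurrence and Lemma~\ref{lem:isotropy}, $N_\xi Z = 0$ at some point. But $N_\xi Z \equiv \xi \neq 0$ modulo $V$, a contradiction.

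\subsection{Proof of Theorem~\ref{thm:geodesics}}
By Theorem~\ref{thm:parallel}, the closure of the flow is a torus of isometries. Periodic elements are dense in its Lie algebra, and those close to $V$ have no zeros. Let $X$ be one of them. Since $\nabla_X X = -\frac{1}{2}\operatorname{grad} g(X,X)$, the orbit of $X$ through a critical point of $g(X,X)$ is a closed geodesic.

\appendix
\section{Some facts on Lie groups and their discrete subgroups}
\label{app:groups}
We use the following known results.
\begin{enumerate}
    \item[(F1)] Let $\R^m$ act linearly on a finite dimensional real vector space by unipotent maps. Then the stabilizer $J$ of a vector is a linear subspace and the orbit is closed, so the orbit map is proper on $\R^m/J$ (see \cite[Section~3.1]{CG}).
    \item[(F2)] (Lie) Consider a finite dimensional Lie algebra of smooth vector fields on an interval that contains a nowhere vanishing field. In suitable local coordinates it consists of all polynomial fields of degree at most $d$, where $d \in \{0,1,2\}$ (see \cite[Chapter~2]{Olver}).
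    \item[(F3)] (Palais) A finite dimensional Lie algebra of complete vector fields integrates to an action of the corresponding simply connected group \cite{Palais}.
    \item[(F4)] (Auslander) Let $\Gamma$ be a discrete subgroup of a Lie group, and let $\NN$ be a closed connected solvable normal subgroup. Then the identity component of $\overline{\Gamma\NN}$ is solvable \cite[Theorem~8.24]{Raghunathan}.
    \item[(F5)] (Malcev) A discrete subgroup of a simply connected nilpotent Lie group is cocompact in the smallest connected closed subgroup that contains it \cite[Chapter~II]{Raghunathan}.
\end{enumerate}

The next result was used in the proof of Proposition~\ref{prop:Heisenberg}.

\begin{proposition}
    \label{prop:discrete}
    Let $Q$ be a connected manifold, and let $\fh$ be a Lie algebra of vector fields on $Q$ that evaluates isomorphically onto every tangent space. Let $\fn \subset \fh$ be an ideal, let $\fj \subset \fn$ be an Abelian subalgebra, and let $V \in \fn$ be non-zero. Assume the following.
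    \begin{enumerate}
        \item The field $V$ is central in $\fh$, and $[\fn,\fn] \subset \R V$.
        \item No non-zero element of $\fj$ is central in $\fn$.
        \item The field $V$ and the elements of $\fj$ are complete, and $Q = C \cdot J$, where $C$ is compact and $J = \exp(\fj)$.
    \end{enumerate}
    Then some orbit of $V$ lies in a compact set along a sequence of times $t_k \to \infty$.
\end{proposition}
\begin{proof}
    \emph{Step 1: all elements of $\fh$ are complete.} Let $\fc$ be an ideal of complete fields, and let $Z \in \fh$ satisfy $[\fj,Z] \subset \fc$. Choose $\varepsilon > 0$ so that the flow $\psi^s$ of $Z$ is defined on $C$ for $|s| < \varepsilon$. By (F3), $\fc$ integrates to a right action.

    For $Y \in \fc$, the integral curve of $Z + Y$ through $q \in C$ is $\psi^s(q) \cdot n(s)$, where $n(s)$ is the curve $\exp(-sZ)\exp(s(Z+Y))$ lifted to the group of $\fc$. So it is also defined for $|s| < \varepsilon$. Every $j \in J$ carries $Z$ to an element of $Z + \fc$, and $Q = C \cdot J$. Hence $\psi^s$ is defined on all of $Q$ for $|s| < \varepsilon$, and $Z$ is complete. Apply this first to $\fc = \R V$ and $Z \in \fn$, and then to $\fc = \fn$ and $Z \in \fh$.

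    By (F3), $Q = \Gamma\backslash H$, where $H$ is simply connected with Lie algebra $\fh$ and $\Gamma$ is discrete. We now regard $J$ as a subgroup of $H$ and $C$ as a compact subset of $H$, so that $H = \Gamma C J$.

    \emph{Step 2: reduction to a solvable group.} Let $\NN = \exp(\fn)$, a closed normal subgroup of $H$, and let $G$ be the identity component of $\overline{\Gamma\NN}$. By (F4), $G$ is solvable. The subgroup $(\Gamma \cap G)\NN$ is dense in $G$. The set $C$ meets only finitely many components of $\overline{\Gamma\NN}$, and each component contains an element of $\Gamma$. So $G = (\Gamma \cap G)C'J$ for a compact set $C' \subset G$.

    We replace $H$ by the universal cover of $G$, and $\Gamma$ by the preimage of $\Gamma \cap G$. After enlarging the compact set, we may thus assume that $H$ is simply connected and solvable, that $\Gamma\NN$ is dense in $H$, and that $H = \Gamma\operatorname{int}(C)J$ with $1 \in C$.

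    Let $\MM$ be the nilradical of $H$. It is simply connected and contains $\NN$ and $[H,H]$. By (F5), $\Gamma \cap \MM$ is cocompact in a connected closed subgroup, whose Lie algebra we denote by $\mathfrak{b}$. If $V \in \mathfrak{b}$, then $\Gamma\exp(\R V)$ is relatively compact in $\Gamma\backslash H$ and we are done.

    \emph{Step 3: elements of $\Gamma$ close to $\NN$.} Let $Y \in \fn$. Since $C\exp(Y)$ is compact, there is a finite subset of $J$ such that, for each $q \in \Gamma C$, one of its elements $j$ satisfies $q\exp(Y)j \in \Gamma C$. Starting from $q = 1$ and iterating, we obtain elements $n_l(Y) \in \NN \cap \Gamma C$ with
    \[
        \log n_l(Y) \equiv lY + Z_l(Y) \pmod{\R V}, \qquad Z_l(Y) \in \fj, \qquad |Z_l(Y)| \leq c_Y\, l.
    \]
    For $Y = V$ we have exactly $n_k(V) = \exp(kV)\exp(Z_k)$, with $Z_k = Z_k(V)$.

    If $(Z_k)$ has a bounded subsequence, we are done. Otherwise, pass to a subsequence along which $|Z_k| \to \infty$ and $Z_k/|Z_k| \to Z \in \fj$. By (1) and (2), there is $Y \in \fn$ with $[Z,Y] = V$. Put $l_k = \lceil |Z_k| \rceil$.

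    Let $\Omega$ be a small symmetric open neighborhood of $1$ in $H$. Since $\Gamma\NN$ is dense, $H = \Gamma\Omega\NN$. So $C \subset \Gamma\Omega\NN_0$ for a finite set $\NN_0 \subset \NN$. Apply this to $n_k(V)$ and $n_{l_k}(Y)$. We obtain elements of $\Gamma$ that, up to factors in the central subgroup $\exp(\R V)$, have the form
    \[
        \gamma_k = \exp(X_k)w_k, \qquad \gamma_k' = \exp(X_k')w_k',
    \]
    where $w_k, w_k' \in \Omega$, and where $X_k, X_k' \in \fn$ satisfy
    \[
        X_k = Z_k + O(1), \qquad X_k' = l_kY + Z_{l_k}(Y) + O(1).
    \]
    Along a further subsequence, $w_k \to w$ and $w_k' \to w'$, while $X_k/l_k \to Z$ and $X_k'/l_k \to Y + Z'$ for some $Z' \in \fj$. We have $|Z'| \leq c_Y$, and this bound does not depend on $\Omega$.

    \emph{Step 4: their commutators.} Central factors do not affect commutators, so $[\gamma_k,\gamma_k'] \in \Gamma \cap \MM$. Omitting the index $k$, and with $z = ww'w^{-1}w'^{-1} \in \MM$, we have
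    \[
        [\gamma,\gamma'] = \exp(X)\exp(\Ad_w X')\exp(-\Ad_{ww'w^{-1}}X)\exp(-\Ad_z X')\,z.
    \]
    By the Baker--Campbell--Hausdorff formula in $\MM$, its logarithm is a polynomial in $(X,X')$ whose coefficients depend continuously on $(w,w')$. By (1), an iterated bracket with two entries from $\fn$ lies in $\R V$, and one with three such entries vanishes. So this polynomial has degree at most $2$, and its quadratic part has the form $\lambda(X,X';w,w')V$. For $w = w' = 1$ the quadratic part is $[X,X']$. Therefore
    \[
        l_k^{-2}\log[\gamma_k,\gamma_k'] \longrightarrow \lambda(Z,Y+Z';w,w')\,V.
    \]

    Since $\fj$ is Abelian, $[Z,Y+Z'] = V$. So $\lambda(Z,Y+Z';1,1) = 1$ for every $Z' \in \fj$. As $|Z'| \leq c_Y$, the limit above is a non-zero multiple of $V$ provided that $\Omega$ was chosen small enough. The left hand side lies in $\mathfrak{b}$. Hence $V \in \mathfrak{b}$, which completes the proof.
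\end{proof}

\end{document}
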